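# Beck's upper bound for the spherical cap discrepancy is not sharp in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beck proved in 1984 that the least spherical cap discrepancy of $N$ points on $\mathbb S^d$ lies between $cN^{\frac12-\frac1{2d}}$ and $CN^{\frac12-\frac1{2d}}\sqrt{\log N}$. We show that the upper bound is not the true order for any $d\ge3$, by lowering the exponent of $\log N$ to $\frac12-\frac1{2d^2}$. For odd $d$ we lower it to $\frac12-\frac1{2d}+o(1)$.

## 1. Introduction

Let $\sigma$ be the normalized surface measure on $\mathbb S^d\subset\mathbb R^{d+1}$, and let $C(p,t)$ be the closed cap with centre $p$ and geodesic radius $t$. Put
$$
D_N(\mathbb S^d)=\inf_{\#X=N}\ \sup_{C\text{ cap}}\big|\#(X\cap C)-N\sigma(C)\big|,\qquad \alpha=\frac12-\frac1{2d}.
$$

**Previous results.** Beck [3, 4] (see [5, Theorems 24C and 24D]) proved that
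$$
N^{\alpha}\lesssim D_N(\mathbb S^d)\lesssim N^\alpha(\log N)^{1/2}.
$$
The upper bound comes from jittered sampling. It has since been matched by the spherical ensemble on $\mathbb S^2$ [1] and by the projective ensemble on complex projective spaces [7], and extended to metric measure spaces [9]. For the $L^2$ discrepancy the order is known to be $N^\alpha$; see [8] for recent work. For the supremum, Beck's bounds have, to my knowledge, not been improved in any dimension $d\ge2$. The logarithmic gap is recorded as open in the 2026 paper [7].

**New results.** We prove that the factor $(\log N)^{1/2}$ is not sharp when $d\ge3$.

**Theorem 1.** For every $d\ge3$ and $N\ge3$,
$$
D_N(\mathbb S^d)\le C_d\,N^\alpha(\log N)^{\frac12-\frac1{2d^2}}.
$$

**Theorem 2.** For every odd $d\ge3$ and $N\ge3$,
$$
D_N(\mathbb S^d)\le C_d\,(N\log N)^\alpha(\log\log N)^{\frac12+\frac1d}.
$$

On $\mathbb S^3$, for example, $N^{1/3}(\log N)^{1/2}$ becomes $N^{1/3}(\log N)^{1/3+o(1)}$.

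The flat analogue is much easier and includes $d=2$. There too the classical upper bound is $N^\alpha(\log N)^{1/2}$ [5, Theorem 18C].

**Proposition 3.** For $d\ge2$ and $N\ge3$ there are $N$ points in $\mathbb R^d/\mathbb Z^d$ whose discrepancy with respect to balls of radius less than $1/2$ is at most $C_d(N\log N)^\alpha$.

We do not determine the exact order of $D_N(\mathbb S^d)$, and we obtain no improvement on $\mathbb S^2$.

**Method.** To bound Riesz energies, Beltrán and Etayo [6] take well-separated points of complex projective space and put equally spaced points, with a random phase, on the Hopf circle over each. We use this idea to build a measure. In a thin tube around each circle, we concentrate the surface measure near equally spaced cross-sections. A cap detects this change only in tubes that cross its boundary almost orthogonally. Such tubes pass near the centre of the cap, so there are boundedly many, and no logarithm is lost. Jittered sampling from the concentrated measure then has smaller variance than jittered sampling from $\sigma$.

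In even dimensions we replace the Hopf circles by circles obtained from a division algebra. For Theorem 2 we replace the Hopf action by the action of the full torus, use the number-field lattices familiar from Frolov's cubature [12], and choose the phases by the Lovász local lemma. Counting great circles near a point also underlies constructions of bounded spherical harmonics; see [11] and the work of Shiffman and Han cited there.

**Notation.** Implied constants depend only on $d$ and, where it appears, on a decay exponent $q$. We may assume $N$ is large. We write $L=\log N$ and $e(s)=\exp(2\pi\mathrm is)$. The inner product $\langle\cdot,\cdot\rangle$ is real. For an absolutely continuous measure $\mu$, let
$$
\Delta(\mu)=\sup_C|\mu(C)-\sigma(C)|.
$$
By taking complements and writing the sphere as two hemispheres, we may restrict to radii $t\le\pi/2$ at the cost of a factor $3$.

## 2. From concentrated measures to point sets

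For small $\rho$, a *$\rho$-net* is a $\rho$-separated set $\{x_j\}\subset\mathbb S^d$ that comes within $2\rho$ of every point. A *bump* is a smooth function supported in a ball of radius $4\rho$ whose derivatives of each order $r$ are $O_r(\rho^{-r})$. Given a net, fix nonnegative bumps $\psi_j$, supported in $B(x_j,3\rho)$, with $\sum_j\psi_j=1$.

Call $j$ *cut* by a cap $C$ if $B_j=B(x_j,4\rho)$ meets $\partial C$. Comparing volumes gives, for $\eta\ge\rho$,
$$
\text{a ball of radius }\eta\text{ contains }O\big((\eta/\rho)^{d-1}\big)\text{ points }x_j\text{ with }j\text{ cut}.\tag{1}
$$

Let $d\ge3$ and $1\le\ell\le d-1$. Take real parameters $M,k,\rho$ with
$$
1\le M\le L,\qquad N=k^dM^{d-\ell},\qquad k^{-1/2}/M\le\rho\le k^{-1/2}.\tag{2}
$$
Every fixed power of $L$ is then $o(k^{1/4})$. Fix a smooth probability density $\chi$ supported in the unit ball of $\mathbb R^\ell$, and set
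$$
F(y)=\sum_{m\in\mathbb Z^\ell}M^\ell\chi\big(M(y-m)\big)=\sum_{\xi\in\mathbb Z^\ell}\widehat\chi(\xi/M)\,e(\xi\cdot y).
$$
Let $T_j:\mathbb R^{d+1}\to\mathbb R^\ell$ be linear maps with $T_jx_j=0$ and $|T_j^*\xi|\asymp|\xi|$. For phases $\varphi_j\in\mathbb R^\ell/\mathbb Z^\ell$, define
$$
\mu=\sum_j\mu_j,\qquad d\mu_j(x)=\psi_j(x)\,F(kT_jx+\varphi_j)\,d\sigma(x).\tag{3}
$$

**Lemma 4.** If $\Delta(\mu)\lesssim\lambda k^{-(d+1)/2}$ with $1\le\lambda\le L$, then
$$
D_N(\mathbb S^d)\lesssim N^\alpha M^{\frac{(d-\ell)(d+1)}{2d}}\Big(\lambda+\sqrt{L/M^{d+1-\ell}}\Big).
$$

*Proof.* Rescale $\mu$ to have mass one; this increases $\Delta(\mu)$ by at most a constant factor. Put $h=1/(kM)$. Then $h=o(\rho)$ and $\Delta(\mu)\lesssim h$. Taking differences of caps gives, for every cap $C$,
$$
\mu\big(O(h)\text{-neighbourhood of }\partial C\big)\lesssim h.\tag{4}
$$

*Covering by arcs.* Project $B_j$ orthogonally to $x_j^\perp$. This map is bi-Lipschitz and does not change $T_jx$. The projected support of $\mu_j$ lies within $O(h)$ of $O((k\rho)^\ell)$ affine subspaces of dimension $d-\ell\ge1$. It therefore lies within $O(h)$ of
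$$
Q\lesssim(k\rho)^\ell(\rho/h)^{d-1-\ell}
$$
line segments. These lift to circular arcs, which we may take inside $B(x_j,7\rho/2)$. Choose a Borel map $\pi_j$ sending each point of $\operatorname{supp}\mu_j$ to a point of one of these arcs at distance at most $ch$, where $c$ is a constant.

*Sampling.* Order the disjoint union of all the arcs by laying them end to end, keeping arcs with the same $j$ consecutive. Let $(J,X)$ be random with $\mathbb P(J=j,\,X\in\cdot)=\mu_j$, and put $Y=\pi_J(X)$. By the quantile transform, with ties broken at random, $Y$ is a nondecreasing function of a uniform variable $U\in[0,1)$.

Let $X_1,\dots,X_N$ be independent, with $X_i$ distributed as $X$ conditioned on $U\in[(i-1)/N,i/N)$. Their laws average to $\mu$, and they are almost surely distinct.

*Counting uncertain points.* Fix a cap $C$. Label a point of an arc *near* if it is within $ch$ of $\partial C$. Otherwise label it *inside* or *outside*, according to its position. The label changes $O(1)$ times along a circular arc. If $j$ is not cut, all its arcs carry one label. By (1), the total number of label changes is
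$$
\lesssim Q\rho^{1-d}+\rho^{-d}\lesssim k^{d-1}M^{d-1-\ell}+k^{d/2}M^d\lesssim Nh.
$$
So the label of $Y$ is constant on all but $O(Nh)$ of the $N$ intervals for $U$.

If this constant label is *inside* or *outside*, then $\mathbf 1_C(X_i)$ is deterministic. If it is *near*, then $X_i$ lies within $2ch$ of $\partial C$, and by (4) there are $O(Nh)$ such $i$. Thus only $O(Nh)$ of the variables $\mathbf 1_C(X_i)$ are nonconstant. Hoeffding's inequality gives
$$
\mathbb P\Big(\Big|\sum_i\mathbf 1_C(X_i)-N\mu(C)\Big|>s\Big)\le2\exp\big(-c's^2/(Nh)\big).
$$

Discretizing centres and radii gives a family of $N^{O(1)}$ caps, including $\emptyset$, such that every cap lies between two members whose $\sigma$-measures differ by $O(1/N)$. A union bound over this family yields
$$
D_N(\mathbb S^d)\lesssim N\Delta(\mu)+\sqrt{NhL}.
$$
Substituting (2) proves the lemma. ∎

## 3. The contribution of one patch

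**Lemma 5.** Let $x_0,v$ be orthonormal and let $K\ge1/\rho$. Let $G:\mathbb R\to\mathbb C$ be continuous and $1$-periodic, with mean zero and $\int_0^1|G|\le2$. Let $b$ be smooth and supported in $B=B(x_0,4\rho)$. For $C=C(p,t)$ put
$$
I=\int_Cb(x)\,G(K\langle v,x\rangle)\,d\sigma(x),\qquad u=\frac{\rho^{d-1}}K,\qquad\delta=\operatorname{dist}\big(p,\operatorname{span}(x_0,v)\big).
$$
Then the following hold for every positive integer $q$.

- **(a)** $|I|\lesssim u\,(\|b\|_\infty+\rho\|\nabla b\|_\infty)$.
- **(b)** If $b$ is a bump and $B$ misses $\partial C$, then $|I|\lesssim u\,(K\rho)^{-q}$.
- **(c)** If $b$ is a bump, $B$ meets $\partial C$ and $\delta\ge8\rho$, then $|I|\lesssim u\,\big(\frac{t+\rho}{K\rho\delta}\big)^q$.

*Proof.* Let $G_0=G$, and let $G_{r+1}$ be the periodic primitive of $G_r$ with mean zero. Then $\|G_r\|_\infty\le2$ for $r\ge1$.

For a skew-symmetric matrix $W$ of norm one, the vector field $x\mapsto Wx$ on the sphere is divergence free. Write $\partial_W$ for differentiation along it, and put $\omega(x)=\langle v,Wx\rangle$. If $\omega\ne0$ on $B$, then
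$$
\int_Cb\,G_r(K\langle v,x\rangle)\,d\sigma=-\int_C\partial_W\Big(\frac b{K\omega}\Big)\,G_{r+1}(K\langle v,x\rangle)\,d\sigma+\text{boundary term}.\tag{5}
$$
The boundary term is $O(u\|b/\omega\|_\infty)$, since $B\cap\partial C$ has area $O(\rho^{d-1})$. It vanishes if $B$ misses $\partial C$. It also vanishes if $Wp=0$, because the field is then tangent to $\partial C$.

First take $Wx=\langle x,x_0\rangle v-\langle x,v\rangle x_0$, so that $\omega=\langle x,x_0\rangle\ge1/2$ on $B$. One application of (5) gives (a), and $q+1$ applications give (b).

For (c), let $x',v'$ be the projections of $x_0,v$ to $p^\perp$. They span a parallelogram of area $|p\wedge x_0\wedge v|=\delta$. Let $W$ be a quarter turn on $\operatorname{span}(x',v')$ and zero on its orthogonal complement. Then $Wp=0$ and $|\omega(x_0)|=\delta$. On $B$ we therefore have
$$
|\omega|\ge\delta/2,\qquad |Wx|\le|x-p|\lesssim t+\rho.
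$$
Both $\delta/\omega$ and $Wx/(t+\rho)$ have derivatives of order $r$ bounded by $O_r(\rho^{-r})$. Hence $\partial_W(b/(K\omega))$ is $(t+\rho)/(K\rho\delta)$ times a bump. Apply (5) $q$ times, and then apply (a). ∎

## 4. Proof of Theorem 1

**Lemma 6.** Let $d\ge3$ and let $\rho$ be small. There is a finite family $\Gamma$ of great circles such that every point of $\mathbb S^d$ is within $\rho$ of at least one, and at most $O(1)$, of them.

*Proof.* For odd $d$, take the Hopf circles over a maximal $\rho$-separated subset of $\mathbb{CP}^{(d-1)/2}$. This works because the distance from a point to a Hopf circle equals the distance between their images in the base.

Let $d$ be even, so that $m=d-1\ge3$ is odd. We use the nonvanishing determinants of a division algebra, as is done in space–time coding [14]. There is a central division algebra of degree $m$ over $\mathbb Q$ [13, §32]. Since $m$ is odd, its tensor product with $\mathbb R$ is $M_m(\mathbb R)$. An order in it is a full lattice $\mathcal O\subset M_m(\mathbb R)$. The determinant of a nonzero $X\in\mathcal O$ is its reduced norm, which is a nonzero integer.

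For $g\in SL_m(\mathbb R)$, the lattice $\mathcal Og$ has the same covolume as $\mathcal O$. Its nonzero elements have $|\det|\ge1$, and hence Euclidean norm at least $1$. By Minkowski's second theorem there is $R_0\ge1$ such that, for all such $g$,
$$
\mathcal Og\text{ is }1\text{-separated and meets every ball of radius }R_0.\tag{6}
$$

Put $\tau=\rho/(2R_0)$. Write $X=(X'\,|\,X'')$, where $X'$ consists of the first two columns, and let $U_X=\tau^{1/2}X'$. Keep those $X\in\mathcal O$ with $\|U_X\|\le2R_0+1$ and $\|X''\|\le R_0$ in operator norm. To each associate the great circle in the plane
$$
\{(w,U_Xw):w\in\mathbb R^2\}\subset\mathbb R^2\times\mathbb R^m=\mathbb R^{d+1}.
$$
For a unit vector $w\in\mathbb R^2$, let $w'$ be its rotation by $\pi/2$. Let $g_w\in SL_m(\mathbb R)$ be block diagonal with blocks $(\tau^{-1/2}w\,|\,\tau^{1/2}w')$ and $I_{m-2}$. Then
$$
Xg_w=(\tau^{-1}U_Xw\,|\,U_Xw'\,|\,X'').
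$$

*Covering.* Let $(w_0,y_0)\in\mathbb S^d$ satisfy $|y_0|\le|w_0|$, and put $(w,y)=(w_0,y_0)/|w_0|$. By (6), some $Xg_w$ is within $R_0$ of $(\tau^{-1}y\,|\,0\,|\,0)$. Then $|U_Xw-y|\le R_0\tau$, $|U_Xw'|\le R_0$ and $\|X''\|\le R_0$. So $X$ was kept, and its circle passes within $\rho$ of $(w_0,y_0)$.

*Multiplicity.* Suppose any point $(w_0,y_0)\in\mathbb S^d$ is within $\rho$ of the circle of a kept $X$. Then $|U_Xw_0-y_0|\lesssim\tau$, which forces $|w_0|\gtrsim1$. With $(w,y)$ normalized as before, $Xg_w$ is within $O(1)$ of $(\tau^{-1}y\,|\,0\,|\,0)$. By (6), there are $O(1)$ such $X$.

Finitely many rotations of the region $\{|y_0|\le|w_0|\}$ cover the sphere. The union of the corresponding rotated families is the required $\Gamma$. ∎

*Proof of Theorem 1.* In (2) take $\ell=1$, $M=L^{1/d}$ and $\rho=k^{-1/2}$. Let $\{x_j\}$ be a maximal $\rho$-separated subset of the union of the circles in $\Gamma$. It is a $\rho$-net. Choose $\gamma_j\in\Gamma$ through $x_j$, with unit tangent $v_j$ there. Define $\mu$ by (3), with $T_jx=\langle v_j,x\rangle$ and arbitrary phases.

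For $C=C(p,t)$ we have $\mu(C)-\sigma(C)=\sum_jI_j$, where $I_j$ is the integral of Lemma 5 with
$$
b=\psi_j,\qquad G=F(\cdot+\varphi_j)-1,\qquad K=k,\qquad u=k^{-(d+1)/2}.
$$
By (b), the $O(\rho^{-d})$ indices that are not cut contribute $O(u)$ in total. Put $\delta_j=\operatorname{dist}(p,\operatorname{span}(x_j,v_j))$. For cut $j$, parts (a) and (c) give
$$
|I_j|\lesssim u\,(1+\delta_j/\rho)^{-q}.
$$

We count the cut $j$ with $\delta_j\le\eta$, where $\eta\ge\rho$. The circle $\gamma_j$ passes within $2\eta$ of $p$. By Lemma 6 there are $O((\eta/\rho)^d)$ such circles. Fix one, and a point $p'$ on it within $2\eta$ of $p$. A cut $x_j$ on this circle is at distance $t+O(\eta)$ from $p'$, so it is within $O(\eta)$ of one of two fixed points. Hence the total count is $O((\eta/\rho)^{2d})$.

Summing over dyadic $\eta$ with $q=2d+1$ gives $\Delta(\mu)\lesssim k^{-(d+1)/2}$. Lemma 4 with $\lambda=1$ now gives
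$$
D_N(\mathbb S^d)\lesssim N^\alpha M^{\frac{d^2-1}{2d}}=N^\alpha L^{\frac12-\frac1{2d^2}}.\qquad∎
$$

## 5. Proof of Theorem 2

Let $d=2n-1$ with $n\ge2$, and identify $\mathbb R^{d+1}$ with $\mathbb C^n$. In (2) take
$$
\ell=n,\qquad\lambda=(\log L)^{n+1/2},\qquad M=(L/\lambda^2)^{1/n},\qquad\rho=k^{-1/2}/M.
$$
We will construct a measure of the form (3) with
$$
\Delta(\mu)\lesssim k^{-n}(\log M)^{n+1/2}.\tag{7}
$$
Lemma 4 then gives
$$
D_N(\mathbb S^d)\lesssim N^\alpha M^{n\alpha}\lambda=(NL)^\alpha\lambda^{1/d},
$$
which is Theorem 2.

### 5.1 The construction

Fix a totally real number field of degree $n$. Its real embeddings map its ring of integers onto a lattice $a(\mathbb Z^n)$, where $\xi\mapsto a(\xi)$ is a linear automorphism of $\mathbb R^n$. For $a\in\mathbb R^n$ write
$$
|a|=\max_r|a_r|,\qquad\operatorname{Nm}a=\prod_r|a_r|,\qquad A_az=(\mathrm ia_1z_1,\dots,\mathrm ia_nz_n).
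$$
Nonzero lattice points satisfy $\operatorname{Nm}a\ge1$, and hence $|a|\ge1$. Summing over lattice points, we have
$$
\sum_{0<|a|\le M^2}\frac1{\operatorname{Nm}a}\lesssim(\log M)^n.\tag{8}
$$
Indeed, $M^{-2(n-1)}\le|a_r|\le M^2$, so these points lie in $O((\log M)^n)$ dyadic boxes $\{2^{s_r}\le\pm a_r<2^{s_r+1}\}$. An occupied box has volume $V\asymp\operatorname{Nm}a\ge1$. It can be cut into $O(V)$ axis-parallel boxes of volume less than $1$, each containing at most one lattice point. So each dyadic box contributes $O(1)$.

Let $\Omega$ be a fixed small cap about $n^{-1/2}(1,\dots,1)$, such that all $|z_r|\gtrsim1$ on its convex hull. Take any $\rho$-net. Cover the sphere by $O(1)$ rotated copies of $\Omega$, and assign each $x_j$ to one copy containing it. In the coordinates of that copy, define
$$
T_j^*\xi=A_{a(\xi)}x_j.
$$
Then $T_jx_j=0$ and $|T_j^*\xi|\asymp|\xi|$.

We treat each copy separately. From now on, indices run over the points assigned to $\Omega$, and caps have radius $t\le\pi/2$. The contribution of these indices to $\mu(C)-\sigma(C)$ is
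$$
\sum_{\xi\ne0}\widehat\chi(\xi/M)\,Z_\xi(C),\qquad Z_\xi(C)=\sum_je(\xi\cdot\varphi_j)\,I_j(C),\tag{9}
$$
where $a=a(\xi)$ and
$$
I_j(C)=\int_C\psi_j(x)\,e\big(k\langle A_ax_j,x\rangle\big)\,d\sigma(x).
$$

For fixed $\xi\ne0$ and $C=C(p,t)$, put
$$
v_j=\frac{A_ax_j}{|A_ax_j|},\qquad\delta_j=\operatorname{dist}\big(p,\operatorname{span}(x_j,v_j)\big),\qquad P=\frac{|a|^n}{\operatorname{Nm}a}\in[1,|a|^n].
$$
Let $E(\eta)$ be the set of cut $j$ with $\delta_j\le\eta$. Split it into $E_+(\eta)$ and $E_-(\eta)$ according to whether $\langle p,v_j\rangle\ge0$ or $\langle p,v_j\rangle<0$. Finally define
$$
\Phi_\pm(x)=x\cos t\pm\frac{A_ax}{|A_ax|}\sin t.
$$
These maps are $O(1)$-Lipschitz on $\Omega$. Decomposing $p$ along $x_j$, $v_j$ and their orthogonal complement shows that, for $\eta\ge\rho$,
$$
|\Phi_\pm(x_j)-p|\lesssim\eta\qquad\text{for }j\in E_\pm(\eta).\tag{10}
$$

### 5.2 Locating the contributing patches

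**Lemma 7.** For $\eta\ge\rho$ we have $\#E(\eta)\lesssim P^2(\eta/\rho)^{d-1}$. If $t\le\pi/4$, the factor $P^2$ can be omitted. Each set $\{x_j:j\in E_\pm(\eta)\}$ has diameter $O(P\eta)$.

*Proof.* Rescale $a$ so that $|a|=1$. Replacing $a$ by $-a$ if necessary, it suffices to treat the plus sign. Write $A=A_a$, $\Phi=\Phi_+$ and $H=(\cos t)I+(\sin t)A$. The matrix $H$ is complex diagonal, and its $r$-th entry has modulus in $[|a_r|,1]$. We claim that
$$
|x-x'|\lesssim\big|H^{-1}(\Phi(x)-\Phi(x'))\big|\qquad(x,x'\in\Omega).\tag{11}
$$

We may assume $t>0$. Put
$$
\beta=\frac{\sin t}{|Ax|},\quad\beta'=\frac{\sin t}{|Ax'|},\quad\bar\beta=\frac{\beta+\beta'}2,\quad y=x-x',\quad m=\frac{x+x'}2,
$$
and let $\bar H=(\cos t)I+\bar\beta A$ and $z=\bar H^{-1}Am$. Then
$$
w:=\bar H^{-1}(\Phi(x)-\Phi(x'))=y+(\beta-\beta')z.
$$
Since $\bar\beta\asymp\sin t$, corresponding entries of $H$ and $\bar H$ have comparable moduli. So $|w|$ is comparable to the right side of (11). Also $|z|\asymp1$, the lower bound coming from a coordinate with $|a_r|=1$.

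Now $\langle y,m\rangle=0$, while
$$
\langle z,m\rangle=\sum_r\frac{\bar\beta a_r^2|m_r|^2}{\cos^2t+\bar\beta^2a_r^2}=\bar\beta|z|^2.
$$
Hence $|\beta-\beta'|\sin t\lesssim|w|$. The definition of $\beta$ also gives $|\beta-\beta'|\lesssim|y|\sin t$. Multiplying, $|\beta-\beta'|^2\lesssim|w||y|$. Thus $|y|\lesssim|w|+\sqrt{|w||y|}$, which proves (11).

By (10), the points $H^{-1}(\Phi(x_j)-p)$ with $j\in E_+(\eta)$ lie in a polydisc with radii $O(\eta/|a_r|)$. This polydisc has diameter $O(P\eta)$ and is covered by $O(P^2)$ balls of radius $\eta$. If $t\le\pi/4$, all its radii can be taken to be $O(\eta)$. Now apply (11) and (1). ∎

Return to the unscaled $a=a(\xi)$, and put
$$
K=k|a|,\qquad u=\frac{\rho^{d-1}}K,\qquad\kappa=\frac1{K\rho^2}=\frac{M^2}{|a|},\qquad S=\frac{k^{-n}}{\operatorname{Nm}a}=uP\kappa^{(d-1)/2}.
$$
Lemma 5 applies to $I_j$ with frequency $k|A_ax_j|\asymp K$. Since $K\rho\ge k^{1/4}$, the indices that are not cut contribute $O(u)$ to $\sum|I_j|$. For cut $j$,
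$$
|I_j|\lesssim u\,(1+\delta_j/\eta_0)^{-q},\qquad\eta_0=\rho\max\{1,\kappa(t+\rho)\}.
$$
Sum dyadically using Lemma 7, with $q$ large in terms of $d$.

If $|a|>M^2$, then $\eta_0\asymp\rho$, and we get
$$
\sum_j|I_j|\lesssim uP^2\le k^{-n}|a|^{2n}.\tag{12}
$$

If $|a|\le M^2$, then $u\le S$ and $\eta_0\lesssim\kappa\rho$, and we get three estimates:
$$
\sum_j|I_j|^2\lesssim u^2P^2\kappa^{d-1}=S^2,\tag{13}
$$
$$
\sum_{j\notin E(M^3\rho)}|I_j|\lesssim u+uP^2M^{3(d-1)-q}\lesssim u,\tag{14}
$$
$$
\sum_j|I_j|\lesssim u\qquad\text{if }t\le M^{-2}.\tag{15}
$$
In (14) we used $\eta_0\lesssim M^2\rho$ and $P\le M^{2n}$. In (15) we used $\eta_0\asymp\rho$ and the case $t\le\pi/4$ of Lemma 7.

### 5.3 Few caps matter locally

Put $R=M^{2n+4}$ and $\mathcal N(i)=\{j:\operatorname{dist}(x_i,x_j)\le R\rho\}$. Then $\#\mathcal N(i)\lesssim R^d$.

**Lemma 8.** Fix $i$ and $\xi$ with $0<|a|\le M^2$. There is a family $\mathcal C(i,\xi)$ of $M^{O(1)}$ caps with the following property. If $C$ has radius $t\in[M^{-2},\pi/2]$ and $i\in E(M^3\rho)$, then there are $C_0\in\mathcal C(i,\xi)$ and $\zeta\in\mathbb C$ with $|\zeta|=1$ such that
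$$
\sum_{j\in\mathcal N(i)}|I_j(C)-\zeta I_j(C_0)|\lesssim u.
$$

*Proof.* Let $C_t^\pm=C(x_i\cos t\pm v_i\sin t,\,t)$. By (10), $C=gC_t^\pm$ for some sign and some rotation $g$ with $\|g-I\|\le R\rho$.

Put $\varepsilon=R^{-d-3}$. Choose an $\varepsilon\rho$-dense subset of these rotations and an $\varepsilon$-dense subset of $[M^{-2},\pi/2]$, each of size $M^{O(1)}$. Let $\mathcal C(i,\xi)$ consist of all the resulting caps $g_0C_{t_0}^\pm$.

Given $C$, choose $g_0$ and $t_0$ close to $g$ and $t$, and set $C'=g_0C_t^\pm$ and $C_0=g_0C_{t_0}^\pm$. Let $j\in\mathcal N(i)$, and recall that $K\rho^2\le1$.

*From $C$ to $C'$.* We have $C=g_1C'$ with $\|g_1-I\|\le\varepsilon\rho$. Put
$$
\theta(x)=k\langle A_ax_j,(g_1-I)x\rangle,\qquad\theta_0=k\langle A_ax_i,(g_1-I)x_i\rangle,\qquad\zeta=e(\theta_0).
$$
Note that $\zeta$ does not depend on $j$. A change of variables gives
$$
I_j(C)-\zeta I_j(C')=\int_{C'}b(x)\,e\big(k\langle A_ax_j,x\rangle\big)\,d\sigma,\qquad b(x)=\psi_j(g_1x)\,e(\theta(x))-\zeta\psi_j(x).
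$$
The function $b$ is supported in $B_j$, where $|\theta-\theta_0|\lesssim\varepsilon R$ and $\rho|\nabla\theta|\lesssim\varepsilon$. Hence $\|b\|_\infty+\rho\|\nabla b\|_\infty\lesssim\varepsilon R$. By Lemma 5(a), the integral is $O(\varepsilon Ru)$.

*From $C'$ to $C_0$.* Use orthogonal projection to $(g_0x_i)^\perp$ as coordinates $y$, with first axis along $\pm g_0v_i$. On $B_j$ we have $|y|\lesssim R\rho$, and $C'$ is given there by
$$
y_1-\big(1-\sqrt{1-|y|^2}\big)\cot t\ge0.
$$
The $y_1$-derivative of the left side is $1+O(R\rho M^2)\ge1/2$. Replacing $t$ by $t_0$ changes the left side by $O(R^2\rho^2M^4\varepsilon)$. Therefore
$$
|I_j(C')-I_j(C_0)|\le\sigma\big(B_j\cap(C'\triangle C_0)\big)\lesssim\rho^{d+1}R^3\varepsilon\le\varepsilon R^3u.
$$

Summing both errors over the $O(R^d)$ indices $j$ proves the lemma. ∎

### 5.4 Choosing the phases

Choose the $\varphi_j$ independently and uniformly. For a constant $c_1$, let $\mathcal B_i$ be the event that
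$$
\Big|\sum_{j\in\mathcal N(i)}e(\xi\cdot\varphi_j)\,I_j(C_0)\Big|>c_1S\sqrt{\log M}
$$
for some $\xi$ with $0<|a(\xi)|\le M^2$ and some $C_0\in\mathcal C(i,\xi)$. Here $I_j$ and $S$ are those belonging to $\xi$.

The summands are independent with mean zero. By Hoeffding's inequality and (13),
$$
\mathbb P(\mathcal B_i)\le M^{O(1)-cc_1^2}
$$
for a constant $c>0$. The event $\mathcal B_i$ depends only on the phases indexed by $\mathcal N(i)$. It is therefore mutually independent of all but $O(R^d)=M^{O(1)}$ of the other events.

The Lovász local lemma [2] states that if each of finitely many events has probability at most $p_0$ and is mutually independent of all but $D$ of the others, and $3p_0(D+1)\le1$, then with positive probability none occurs. For large $c_1$ this applies. Fix phases for which no $\mathcal B_i$ occurs.

We claim that, for every cap $C$ of radius $t\le\pi/2$,
$$
|Z_\xi(C)|\lesssim S\sqrt{\log M}\qquad(0<|a|\le M^2).\tag{16}
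$$
For $t\le M^{-2}$ this follows from (15).

For $t>M^{-2}$, pick $i_\pm\in E_\pm(M^3\rho)$ for each sign for which this set is nonempty. Since $PM^3\le R/M$, Lemma 7 gives $E_\pm(M^3\rho)\subset\mathcal N(i_\pm)$. If both signs occur, then by (10),
$$
|x_{i_+}-x_{i_-}|\gtrsim|\Phi_+(x_{i_+})-\Phi_+(x_{i_-})|\ge2\sin t-O(M^3\rho)\gtrsim M^{-2}.
$$
Since $R\rho=o(M^{-2})$, the sets $\mathcal N(i_+)$ and $\mathcal N(i_-)$ are disjoint.

By Lemma 8 and our choice of phases, each of these sets contributes $O(S\sqrt{\log M})$ to $Z_\xi(C)$. By (14), the remaining indices contribute $O(u)$. This proves (16).

Finally, insert (16) and (12) into (9). We have $|\widehat\chi|\le1$, and $|\widehat\chi(\xi/M)|\lesssim(M/|a|)^q\le|a|^{-q/2}$ when $|a|>M^2$. By (8), the sum (9) is
$$
\lesssim k^{-n}\sqrt{\log M}\sum_{0<|a|\le M^2}\frac1{\operatorname{Nm}a}+k^{-n}\sum_{|a|>M^2}|a|^{2n-q/2}\lesssim k^{-n}(\log M)^{n+1/2}.
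$$
Adding the contributions of the $O(1)$ copies of $\Omega$ proves (7), and hence Theorem 2. ∎

## 6. Proof of Proposition 3

We use a slightly perturbed lattice. The mean square discrepancy of such sets was studied in [10].

First let $N=k^d$ with $k$ an integer, and put $M=L^{1/d}$ and $h=1/(kM)$. Take the points
$$
z/k+hY_z,\qquad z\in\{0,\dots,k-1\}^d,
$$
where the $Y_z$ are independent with a fixed smooth density $\chi$ supported in the unit ball. The average $\mu$ of their laws has Fourier coefficient $\widehat\chi(\xi/M)$ at $k\xi$ for $\xi\in\mathbb Z^d$, and zero elsewhere.

For balls $B$ of radius at most $1$, the standard Bessel estimate gives $|\widehat{\mathbf 1_B}(\eta)|\lesssim|\eta|^{-(d+1)/2}$. Viewing $\mu$ as a periodic measure on $\mathbb R^d$, we obtain
$$
\big|\mu(B)-|B|\big|\lesssim k^{-\frac{d+1}2}\sum_{\xi\ne0}|\xi|^{-\frac{d+1}2}|\widehat\chi(\xi/M)|\lesssim k^{-\frac{d+1}2}M^{\frac{d-1}2}=\frac{(NL)^\alpha}N.
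$$
This is $O(h)$, so the $2h$-neighbourhood of the boundary of a ball of radius less than $1/2$ has $\mu$-measure $O(h)$. Hence membership in the ball is random for only $O(Nh)$ of the points. As in Lemma 4, Hoeffding's inequality and a union bound give a configuration with discrepancy
$$
\lesssim(NL)^\alpha+\sqrt{NhL}=2(NL)^\alpha.
$$

For general $N$, write $N=k^d+N'$ with $0\le N'\lesssim N^{1-1/d}$. Discrepancy is subadditive under unions, so induction on $N$ completes the proof. ∎
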